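\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\1}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\EP}{\mathsf{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Co}{\mathscr{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Extreme values and multiplicative chaos for the characteristic polynomial of the two--dimensional Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

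\begin{document}
\maketitle

\begin{abstract}
Let $\Psi_N$ be the centered logarithm of the modulus of the characteristic polynomial of the planar Coulomb gas with quadratic potential, at inverse temperature $\beta$. For every $0<\beta\le 2$, we prove that the recentered maximum of $\Psi_N$ in the bulk converges in law to a Gumbel variable shifted by the log--mass of the critical Gaussian multiplicative chaos, and that the powers of the characteristic polynomial converge to the Liouville measures in the whole subcritical phase. For every $\beta>0$, we describe all limit points of the maximum and of the subcritical, critical and supercritical powers. They are the predicted objects, except that the chaos is multiplied by an independent density which depends only on the local state of the gas. The main tool is a comparison inequality of Kahane type, derived from Ward's identity, which replaces all scales of $\Psi_N$ above a fixed microscopic one by an independent Gaussian field.
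\end{abstract}

\section{Introduction and main results}

The two--dimensional Coulomb gas at inverse temperature $\beta>0$ is the random configuration $(\lambda_1,\dots,\lambda_N)\in\C^N$ with law
\begin{equation}\label{gas}
\d\P_N\propto\prod_{j<k}|\lambda_j-\lambda_k|^\beta\prod_{j}e^{-\beta N|\lambda_j|^2/2}\,\d^2\lambda_j .
\end{equation}
When $\beta=2$, these points are the eigenvalues of a complex Ginibre matrix and they form a determinantal process. No such structure is known at other temperatures. For all $\beta$, the empirical measure converges to the uniform probability measure $\sigma$ on the unit disk $\D$. We write $\D_r=\{|z|<r\}$ and study the field
\begin{equation}
\Psi_N(z):=\sum_{j=1}^N\log|z-\lambda_j|-N\int\log|z-w|\,\sigma(\d w).
\end{equation}

By the central limit theorems of \cite{RV07,LS18,BBNY19}, up to an additive constant, $\Psi_N$ converges as a random distribution to the centered Gaussian field $\G$ on $\D$ with covariance $\beta^{-1}\log|z-w|^{-1}$. Set
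\[
\gamma_*:=2\sqrt\beta,\qquad m_N:=\frac1{\sqrt\beta}\Big(\log N-\frac34\log\log N\Big).
\]
For $\gamma<\gamma_*$, let $\mu^\gamma_\G$ be the Gaussian multiplicative chaos (GMC), or Liouville measure, $e^{\gamma\G}\d^2z/\E e^{\gamma\G}$. Let $\mu_\G^{\gamma_*}$ be the critical chaos.

For the Ginibre ensemble, Lambert \cite{Lam20} determined the leading order of the maximum of $\Psi_N$ and stated two predictions. The first is that $\max\Psi_N-m_N$ converges in law. The second is that $e^{\gamma\Psi_N}/\E e^{\gamma\Psi_N}$ converges to $\mu^\gamma_\G$. For general $\beta$, the next order of the maximum and the convergence to $\mu_\G^\gamma$ are posed as open problems in \cite[Section 1.5]{LLZ24}, and the latter again in \cite[Section 1.2]{BDHK}. Our first result establishes both predictions in the bulk on a whole interval of temperatures.

\begin{theorem}\label{thm:main}
Let $0<\beta\le2$.
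\begin{itemize}
\item[\rm(i)] There is a constant $C_\beta\in(0,\infty)$ such that for all $0<r<1$ and $y\in\R$,
\[
\lim_{N\to\infty}\P_N\Big[\max_{|z|\le r}\Psi_N(z)-m_N\le y\Big]=\E\exp\big(-C_\beta\,e^{-\gamma_*y}\mu_\G^{\gamma_*}(\D_r)\big).
\]
\item[\rm(ii)] For all $0<\gamma<\gamma_*$, in law for the vague topology on $\D$,
\[
\frac{\prod_{j}|z-\lambda_j|^\gamma}{\E\prod_{j}|z-\lambda_j|^\gamma}\,\d^2z\ \longrightarrow\ \mu_\G^\gamma .
\]
\end{itemize}
\end{theorem}

These limits feel the microscopic arrangement of the particles, and the gas is expected to have phase transitions at low temperature. To state a result for all $\beta$, we record this arrangement through the \emph{tagged empirical field} of \cite{LS17},
\[
\EP_N:=\int\delta_{(z,\ \sum_j\delta_{\sqrt N(\lambda_j-z)})}\,\sigma(\d z).
\]
This is a random probability measure on pairs made of a point of $\overline\D$ and a locally finite configuration. Its intensity is bounded, so the sequence $(\EP_N)$ is tight. A limit point has the form $\EP=\sigma(\d z)\,\EP_z$, where $\EP_z$ is the (possibly random) law of a point process: the state of the gas near $z$.

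For any $\gamma>0$, define
\[
\mu_N^\gamma(\d z):=\frac{e^{\gamma\Psi_N(z)}}{Z_N}\,\d^2z,\qquad
Z_N:=\begin{cases}N^{\gamma^2/4\beta},&\gamma<\gamma_*,\\ N/\sqrt{\log N},&\gamma=\gamma_*,\\ e^{\gamma m_N}/N,&\gamma>\gamma_*.\end{cases}
\]

\begin{theorem}\label{thm:all}
Let $\beta>0$ be arbitrary, and let $N\to\infty$ along any sequence such that $\EP_N$ converges in law to some $\EP$. For each $\gamma\in(0,\infty]$, there is a random function $\Theta_\gamma\ge0$ on $\D$, with $\Theta_\gamma(z)$ a measurable function of $\EP_z$, such that the following holds with $\G$ independent of $\EP$.
\begin{itemize}
\item[\rm(i)] For $\gamma<\infty$, we have $0<\Theta_\gamma<\infty$, and $(\EP_N,\mu_N^\gamma)$ converges in law to $(\EP,\mathcal M^\gamma)$, with the vague topology on $\D$. If $\gamma\le\gamma_*$, then $\mathcal M^\gamma=\Theta_\gamma\,\mu_\G^\gamma$. If $\gamma>\gamma_*$, then $\mathcal M^\gamma$ is the atomic measure determined by
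\[
\E\big[e^{-\mathcal M^\gamma(f)}\,\big|\,\EP,\G\big]=\exp\Big(-\int f^{\gamma_*/\gamma}\,\Theta_\gamma\,\d\mu_\G^{\gamma_*}\Big),\qquad f\ge0 .
\]
\item[\rm(ii)] For $0<r<1$, we have $0<\int_{\D_r}\Theta_\infty\,\d\mu_\G^{\gamma_*}<\infty$ almost surely, and for all $y\in\R$,
\[
\P_N\Big[\max_{|z|\le r}\Psi_N(z)-m_N\le y\Big]\longrightarrow\E\exp\Big(-e^{-\gamma_*y}\int_{\D_r}\Theta_\infty\,\d\mu_\G^{\gamma_*}\Big).
\]
\end{itemize}
\end{theorem}

\subsection{Comments on Theorems \ref{thm:main}--\ref{thm:all} and further results}

Some consequences of Theorem \ref{thm:all} do not involve $\Theta_\gamma$. At every temperature, each limit point of the maximum is a randomly shifted Gumbel law. For $\gamma\le\gamma_*$, each limit point of $\mu_N^\gamma$ is equivalent to a Liouville measure. For $\gamma>\gamma_*$, the normalized atoms of each limit point in $\D_r$ have the Poisson--Dirichlet law of parameter $\gamma_*/\gamma$.

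At any temperature where $\EP_N$ tends to a deterministic limit with $\EP_z$ independent of $z$, all the $\Theta_\gamma$ are constants and the whole sequence converges. This is the case for $\beta\le2$. We do not prove that $\Theta_\gamma$ is constant for $\beta>2$, and we see no reason why two coexisting phases should give it the same value.

\medskip

Part (i) of Theorem \ref{thm:main} is a planar counterpart of the Fyodorov--Hiary--Keating conjecture \cite{FHK12}. For the circular $\beta$-ensembles, tightness of the maximum was proved in \cite{CMN18} and convergence in \cite{PZ25}. Both works use a recursion with independent coefficients, which has no known analogue for \eqref{gas}. For the Coulomb gas at general $\beta$, Lambert--Lebl\'e--Zeitouni \cite{LLZ24} obtained the leading order of the maximum, together with convergence to GMC after a mesoscopic regularization. Peilen \cite{Pei25} treated general potentials. Without regularization, subcritical convergence was proved for $\beta=2$ by Bourgade--Dubach--Hartung--Keles \cite{BDHK}, using determinantal methods. For matrices with independent entries, see \cite{CL25,CL26,CFG26}.

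For $\beta\le2$, Boursier--Lebl\'e \cite{BoL26} recently proved uniqueness of the Gibbs state and exponential decay of correlations. We only need an averaged form of uniqueness, which we deduce from earlier results in Section \ref{sect:high}.

\medskip

The method also gives the order of the joint moments, including for merging points. For $\beta=2$, exact asymptotics at separated points are found in \cite{WW19,BDHK}.

\begin{theorem}\label{thm:FH}
Fix $\beta>0$, $0<r<1$ and $\gamma_1,\dots,\gamma_n>0$. For large $N$, uniformly in $z_1,\dots,z_n\in\overline{\D_r}$,
\[
\E\prod_{k}e^{\gamma_k\Psi_N(z_k)}\asymp\prod_kN^{\gamma_k^2/4\beta}\prod_{j<k}\big(|z_j-z_k|\vee N^{-1/2}\big)^{-\gamma_j\gamma_k/\beta}.
\]
\end{theorem}

\subsection{Outline of the article}

All the theorems rest on Proposition \ref{prop:comp}, stated in Section \ref{sect:comp}. It bounds suitable increasing functionals of $\Psi_N$ from both sides by the same functionals of a sum of two independent fields. One is Gaussian and the other is, up to a small error, a local function of the gas. No barrier estimate for the gas is then needed: in Sections \ref{sect:gmc}--\ref{sect:high} we deduce our results from known theorems on Gaussian fields.

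Proposition \ref{prop:comp} is proved in Section \ref{sect:gauss} by an interpolation in the spirit of Kahane \cite{Kah85}. Gaussian integration by parts is replaced by Ward's identity \cite{Joh98,AHM15}. Related uses of integration by parts appear in \cite{NPV14,LLW19}. The resulting errors are not uniformly small in space. We compensate them by a random drift which also controls its own derivatives.

Section \ref{sect:ani} bounds the quadratic term of Ward's identity, called the anisotropy. Its smallness was derived in \cite{LS18,BBNY19,Ser23} from expansions of the free energy. We obtain the bound that we need by moving the particles inside a random ellipse.

\section{Comparison with a Gaussian field}\label{sect:comp}

\subsection{Notation and a priori estimates}

We fix $\beta>0$ and $0<r<1$. Constants $c,C>0$ may change from line to line and may depend on $\beta,r,\gamma$. We use $z,w$ for macroscopic points and $a,b,x,y$ for microscopic points. Through $x=\sqrt Nz$, a function of one variable is also viewed as a function of the other. We write $D(a,s)$ for a disk and set
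\[
x_j=\sqrt N\lambda_j,\qquad X=\sum_j\delta_{x_j},\qquad \rho=\tfrac1\pi\1_{D(0,\sqrt N)}\,\d^2x,\qquad\nu=X-\rho,\qquad\Lambda=\{|x|\le r\sqrt N\}.
\]
Let $\mathfrak m=1/\beta-1/4$. We rely on the following known estimates.

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[\rm(a)] {\rm(\cite[Theorem 1]{AS21}, \cite[Corollary 2.1]{Ser23}; see also \cite[Section 2]{LLZ24}.)} If $\varphi$ is supported in a disk of radius $s\ge1$ contained in $\Lambda$ and $\|\nabla^j\varphi\|_\infty\le s^{-j}$ for $0\le j\le4$, then $\E e^{c|\nu(\varphi)|}\le C$ and $\E e^{c\nu(\varphi)^2}\le e^{Cs^2}$.
\item[\rm(b)] {\rm(\cite[Theorem 1]{LS18}, which is proved in this form.)} For a fixed $f\in\Co^4_c(\C)$ of the variable $z$,
\[
\log\E e^{\nu(f)}\to\frac{\mathfrak m}{2\pi}\int_\D\Delta f+\frac1{4\pi\beta}\int_\C|\nabla f^\D|^2,
\]
where $f^\D$ is the bounded harmonic extension of $f|_{\overline\D}$.
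\item[\rm(c)] {\rm(\cite{CHM18}.)} If $f$ is a $1$-Lipschitz function of $z$ with $|f|\le1$, then $\P_N[|\nu(f)|\ge u]\le e^{-cu^2+CN\log N}$. Moreover $\P_N[\max_j|\lambda_j|\ge u]\le e^{-cNu^2}$ for $u\ge C$.
\end{itemize}
\end{theorem}

By the last bound and H\"older's inequality, (b) extends to smooth functions with logarithmic growth.

Fix a smooth radial probability density $\phi$, supported in $\D$, with $\widehat\phi\ge0$. Let $\phi_s=s^{-2}\phi(\cdot/s)$ and $L_s=\log|\cdot|*\phi_s$. Then $L_s$ increases with $s$ and equals $\log|\cdot|$ outside $D(0,s)$. Put
\[
\Psi^s(x):=\int L_s(x-y)\,\nu(\d y),\qquad\Psi^0:=\Psi_N .
\]
For $x\in\Lambda$ and $0\le\eta\le\ell\le(1-r)\sqrt N$, we have
\begin{equation}\label{sub}
\Psi^\eta(x)\le\Psi^\ell(x)+\ell^2/2,\qquad\text{and}\qquad|\Psi^0(x)-\Psi^\eta(x)|\le\eta^2/2\ \text{ if }X(D(x,\eta))=0 .
\end{equation}

\subsection{The comparison inequality}

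Given $0<\eta\le1\le\ell$, let
\[
\xi:=\Psi^\eta-\Psi^\ell+\mathfrak m,\qquad C_1:=\beta^{-1}(\log\sqrt N-L_\ell),\qquad C_2:=C_1*\phi_\ell .
\]
In the bulk, $\xi(x)$ is a fixed continuous function of the configuration seen from $x$ within distance $\ell$. The field $\G^\ell=\G*\phi_\ell$ (convolution in the variable $x$) has covariance $C_2(x-y)$. Since $0\le\widehat\phi\le1$, there is a smooth stationary Gaussian field $Y$ with covariance $2(C_1-C_2)$. Its law does not depend on $N$, its range is $2\ell$, and its variance does not depend on $\ell$. We take $X,\G,Y$ independent.

Let $U(m)=m/(1+m)$. We call \emph{$\gamma$-functional} a map on $\Co(\Lambda)$ of one of the forms
\[
F(h)=U\Big(\int e^{\gamma h}\d\tau\Big)\qquad\text{or}\qquad F(h)=\exp\Big(\int h\,\d\tau\Big),
\]
where $\tau$ is a finite positive measure on $\Lambda$, with mass at most $\gamma$ in the second case. The first derivative of $F$ is a positive measure $F'(x)\tau(\d x)$. The second derivative is a symmetric signed measure $F''$ on $\Lambda^2$, and a direct computation gives
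\begin{equation}\label{F2}
\int_{y\in\Lambda}|F''|(\d x,\d y)\le3\gamma\,F'(x)\tau(\d x).
\end{equation}
A bounded Lipschitz function $\Xi>0$ of $(x_1,\dots,x_N)$ is \emph{admissible} if $\sum_j|\nabla_j\log\Xi|\le1$, or if $\max_j|\nabla_j\log\Xi|\le N^{-3/4}$.

\begin{proposition}\label{prop:comp}
Fix $\gamma>0$ and $\eta\in(0,1]$. There are $c,C>0$ with the following property. For every $\ell\ge1$ and $N\ge N_0(\ell)$, there is a continuous field $R\ge0$ on $\Lambda$, which is a function of $X$, such that
\begin{equation}\label{Rest}
\sup_{x\in\Lambda}\E\exp\big(c\,\ell^{1/16}R(x)\big)\le C
\end{equation}
and, for every $\gamma$-functional $F$ and every admissible $\Xi$,
\begin{equation}\label{comp}
\E\big[\Xi\,F(\G^\ell+Y+\xi-R)\big]\le\E\big[\Xi\,F(\Psi^\eta)\big]\le\E\big[\Xi\,F(\G^\ell+Y+\xi+R)\big].
\end{equation}
\end{proposition}

The proof is postponed to Section \ref{sect:gauss}. We first check that the large values of $R$ are negligible.

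\begin{lemma}\label{lem:bad}
For fixed $\eta$, large $\ell$ and $N\ge N_0(\ell)$, we have $\sup_\Lambda\E\big[e^{\gamma(\xi+R)}\1_{R>\ell^{-1/32}}\big]\le\exp(-\ell^{1/40})$.
\end{lemma}

\begin{proof}
Apply \eqref{comp} with parameter $4\gamma$ to $F(h)=e^{4\gamma h(x)}$, and call $R'$ the corresponding error field. Use the lower bound at scale $\ell$ and the upper bound at a fixed large scale $\ell_0$, where $\xi\le C$ by \eqref{sub}. The variances of $\G^{\ell_0}$ and $\G^\ell$ differ by $\beta^{-1}\log(\ell/\ell_0)$, so $\E e^{4\gamma(\xi-R')}\le C\ell^C$. By \eqref{Rest} and the Cauchy--Schwarz inequality, $\E e^{2\gamma\xi}\le C\ell^C$. Using these two inequalities once more gives the claim.
\end{proof}

\subsection{Moments: Proof of Theorem \ref{thm:FH}}

Let $a_k=\sqrt Nz_k$, let $F(h)=\exp\sum_k\gamma_kh(a_k)$, and let $\mathcal Z$ be the right side in Theorem \ref{thm:FH}. Apply \eqref{comp} with $\eta=1$ and a fixed large $\ell$. We have $\E F(\G^\ell+Y)\asymp\mathcal Z$, $\xi\le C$ and $\E|\xi|\le C$. Hence H\"older's and Jensen's inequalities give $\E F(\Psi^1)\asymp\mathcal Z$. The upper bound follows from \eqref{sub}.

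Let $\P^*\propto F(\Psi^1)\P_N$. The weight $\Xi=1+\sum_je^{-|x_j-a_k|}$ is admissible, and $\E\,\Xi^2\le C$ by Theorem \ref{thm:known}(a). So \eqref{comp} yields $\E^*X(D(a_k,2))\le C$. Let $u^*$ be the one--point function of $\P^*$. For each $y$, the function $e^{\beta|x-y|^2/2}u^*(x)$ is a mixture of exponentials of subharmonic functions, so it is subharmonic. Therefore $u^*\le C$ on $D(a_k,1)$. It follows that $\E^*[(\Psi^0-\Psi^1)(a_k)]\ge-C$, and Jensen's inequality under $\P^*$ gives the lower bound. \qed

\medskip

For $n=1$, the bound on $u^*$ and \eqref{sub} also show that, with $C$ independent of $\eta\le1$ and $x\in\Lambda$,
\begin{equation}\label{L1}
\E\big|e^{\gamma\Psi^0(x)}-e^{\gamma\Psi^\eta(x)}\big|\le C\,\E\big[e^{\gamma\Psi^1(x)}\big(\eta^2+X(D(x,\eta))\big)\big]\le C\eta^2N^{\gamma^2/4\beta}.
\end{equation}

\section{Multiplicative chaos: Proof of Theorem \ref{thm:all}(i)}\label{sect:gmc}

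Fix $0<\gamma<\infty$ and set
\[
\alpha=\min(1,\gamma_*/\gamma),\qquad\mu=\mu_\G^{\gamma\wedge\gamma_*},\qquad M_N(\d z)=Z_N^{-1}e^{\gamma\G^\ell}\d^2z,\qquad U_\alpha(t)=\int_0^\infty(1-e^{-tu^\alpha})e^{-u}\d u .
\]
Note that $U_1=U$, and that $\E e^{-um}=e^{-tu^\alpha}$ for all $u\ge0$ implies $\E U(m)=U_\alpha(t)$. The function $U_\alpha$ is strictly increasing and $|U_\alpha(e^\theta t)-U_\alpha(t)|\le|\theta|$. The numbers $\E U(um)$, $u>0$, determine the law of a random variable $m\ge0$.

\subsection{Gaussian chaos with an oscillating weight}

Suppose that the covariances of two centered continuous Gaussian fields $G,G'$ differ by at most $\epsilon$. By Gaussian integration by parts and \eqref{F2}, the function $t\mapsto\E F(\sqrt t\,G+\sqrt{1-t}\,G'+2\gamma\epsilon t)$ is non-decreasing. Thus, for any $\gamma$-functional,
\begin{equation}\label{kahane}
\E F(G')\le\E F(G+2\gamma\epsilon).
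\end{equation}

Let $\mathrm h$ be the discrete Gaussian free field on $\Z^2\cap D(0,\sqrt N-2)$ with zero boundary values, normalized to have variance $\beta^{-1}\log\sqrt N+O(1)$ at the origin. We extend functions on $\Z^2$ to step functions on $\C$. Let $H$ be an independent Gaussian field on $\D$ with covariance $-\beta^{-1}\log|1-z\bar w|$. A \emph{peak} is a vertex where $\mathrm h$ is maximal within distance $N^{1/4}$. We use the following results.

\begin{theorem}\label{thm:gauss}
\begin{itemize}
\item[\rm(a)] {\rm(\cite{Kah85,Ber17,DRSV14,JSW19,Pow21}.)} If $\gamma\le\gamma_*$, then $M_N\to c_\ell\mu$ in probability, for a constant $c_\ell>0$. The measure $\mu$ has full support and no atoms.
\item[\rm(b)] {\rm(\cite{BL18,BL20,BGL24}.)} The triples $(x/\sqrt N,\ \mathrm h_x+H(x/\sqrt N)-m_N,\ \mathrm h_x-\mathrm h_{x+\cdot})$, indexed by the peaks $x$, converge in law, locally in $\D$, to a Poisson process with random intensity $c\,\mu_\G^{\gamma_*}(\d z)\otimes e^{-\gamma_*t}\d t\otimes\mathsf D$. Here $\mathsf D$ is a deterministic law on $[0,\infty)^{\Z^2}$. For $\gamma>\gamma_*$, the sum $\sum_xe^{\gamma(\mathrm h_x-m_N)}$ is tight.
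\item[\rm(c)] {\rm(\cite{DZ14,BL18}.)} For fixed $A$, the probability that two vertices with $\mathrm h\ge m_N-A$ are at a distance in $[K,\sqrt N/K]$ tends to $0$ as $N\to\infty$ and then $K\to\infty$.
\end{itemize}
\end{theorem}

In (b), the references treat $\mathrm h$ alone. Adding $H$ multiplies their intensity by $e^{\gamma_*H}$, which turns it into the critical chaos of $\G$. By stationarity of $\G$ and Fubini's theorem, $\mu$ almost surely gives no mass to a fixed Lebesgue--null set.

The usual asymptotics of the lattice Green function show that on compact subsets of $\D$, for large $N$,
\begin{equation}\label{dgff}
G':=\mathrm h*\phi_\ell+H\quad\text{has covariance }C_2(x-y)+O(1/\ell),\qquad\text{and}\qquad e^{\gamma\,\mathrm h*\phi_\ell}\le e^{\gamma\mathrm h}*\phi_\ell .
\end{equation}

\begin{lemma}\label{lem:transl}
There is a function $\omega$, independent of $\ell$, with $\omega(0+)=0$ and the following property. If the $W_N\ge0$ are independent of $\G$, supported in $\overline{\D_r}$, and $\E\int W_N\d^2z\le\epsilon$, then $\limsup_N\E[1\wedge M_N(W_N)]\le\omega(\epsilon)$.
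\end{lemma}

\begin{proof}
Let $r<r'<1$. By stationarity, we may translate $W_N$ by an independent uniform point of $\D_{r'-r}$. Jensen's inequality then gives $\E[1\wedge M_N(W_N)]\le\E[1\wedge C\epsilon M_N(\D_{r'})]$. For $\ell=1$, the variables $M_N(\D_{r'})$ are tight as the real parameter $N$ tends to infinity. This follows from Theorem \ref{thm:gauss}, together with \eqref{kahane} and \eqref{dgff} if $\gamma>\gamma_*$. For general $\ell$, the law of $Z_NM_N$ depends only on $N/\ell^2$, and $Z_{N/\ell^2}\le Z_N$ for large $N$.
\end{proof}

\begin{lemma}\label{lem:weight}
Let $W_N\ge0$ be deterministic functions, bounded in $L^2(\D_r,\d^2z)$.
\begin{itemize}
\item If $\gamma\le\gamma_*$, assume that $W_N\to\overline W$ weakly in $L^2(\D_r)$, and put $\Theta=c_\ell\overline W$.
\item If $\gamma>\gamma_*$, assume that the image of $\sigma|_{\D_r}$ under $z\mapsto(z,W_N(\sqrt Nz+\cdot))\in\D_r\times\Co(\C)$ converges weakly to $\sigma(\d z)\mathsf Q_z(\d W)$, and put
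\[
\Theta(z)=c_\gamma\iint\Big(\int e^{-\gamma(\mathcal D*\phi_\ell)(y)}W(y)\,\d^2y\Big)^\alpha\mathsf D(\d\mathcal D)\,\mathsf Q_z(\d W)
\]
for a suitable constant $c_\gamma>0$.
\end{itemize}
Then, for $0\le f\in\Co_c(\D_r)$, every limit point of $\E U(M_N(W_Nf))$ lies between the two numbers $\E U_\alpha\big(e^{\pm C/\ell}\mu(\Theta f^\alpha)\big)$. In particular, $\mu(\Theta f^\alpha)<\infty$ almost surely.
\end{lemma}

\begin{proof}
The last assertion follows from the first one, applied to small multiples of $f$, and Lemma \ref{lem:transl}. We have $\|(W_N-A)_+\|_{L^1}\le C/A$. By Lemma \ref{lem:transl} and monotone convergence, after passing to a subsequence, we may therefore assume that the $W_N$ are uniformly bounded.

We now randomize the position of the weight. Let $\sum_{u\in\Z^2}\chi(\cdot-u)=1$ with $0\le\chi\in\Co_c^\infty$, and let $(V_u)$ be i.i.d.\ with a smooth density supported in $\D$. For small $\epsilon>0$, define
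\[
Tz=z+\epsilon^2\sum_uV_u\,\chi(z/\epsilon-u).
\]
This is a diffeomorphism with derivative $\mathrm{Id}+O(\epsilon)$. Since $|x||\nabla C_2(x)|\le1/\beta$, given $T$ the covariances of $\G^\ell$ and $\G^\ell\circ T^{-1}$ differ by $O(\epsilon)$. By \eqref{kahane} and a change of variables, we may replace $M_N(W_Nf)$ by
\[
I_N:=M_N\big((W_Nf)\circ T\big),
\]
up to factors $e^{O(\epsilon)}$ inside $U$. We let $N\to\infty$ and then $\epsilon\to0$.

The point $Tz$ has a density $p_z\le C\epsilon^{-4}\1_{D(z,\epsilon^2)}$, and $z\mapsto p_z$ is continuous in $L^1$. Hence $\int p_zg\to g(z)$ almost everywhere as $\epsilon\to0$, for every bounded $g$, and so also $\mu$-almost everywhere. Moreover, the images of points at mutual distances larger than $C\epsilon$ are independent.

\emph{The case $\gamma\le\gamma_*$.} Given $\G$, the variance of $I_N$ is at most $C\,M_N^{\otimes2}(\{z,w\in\D_r:|z-w|\le C\epsilon\})$. This tends to $0$ in probability because $\mu$ has no atoms. The conditional mean is $\int(\int p_zW_Nf)\,M_N(\d z)$. As $N\to\infty$, the inner integral converges to $\int p_z\overline Wf$, uniformly in $z$. Thus $I_N\to c_\ell\mu(\overline Wf)$ in probability in the double limit.

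\emph{The case $\gamma>\gamma_*$.} By \eqref{kahane} and \eqref{dgff}, we may replace $\G^\ell$ by $G'$, at the cost of the factors $e^{\pm C/\ell}$. Then
\[
I_N=\int e^{\gamma(G'(x)-m_N)}\big((W_Nf)\circ T\big)(x)\,\d^2x .
\]
For $\gamma_*<\gamma'<\gamma$, the vertices with $\mathrm h<m_N-A$ contribute at most $e^{-(\gamma-\gamma')A}\sum_xe^{\gamma'(\mathrm h_x-m_N)}$ to $\sum_xe^{\gamma(\mathrm h_x-m_N)}$. By Theorem \ref{thm:gauss}(b)--(c) and \eqref{dgff}, we may thus restrict $I_N$ to the $K$-neighborhoods of the peaks above level $m_N-A$. The error is small in probability, uniformly in $\epsilon$, when $A$ and then $K$ are large.

These peaks converge to finitely many points $(z_i,t_i,\mathcal D_i)$ of the Poisson process, and the $z_i$ are distinct. For small $\epsilon$, the weights seen from their images under $T$ are independent. As $N\to\infty$, their laws converge to $\int p_{z_i}(w)\mathsf Q_w\,\d^2w$, and these laws converge to $\mathsf Q_{z_i}$ as $\epsilon\to0$. On each $K$-neighborhood, $T$ differs from a translation by $O(\epsilon K)$. Removing the truncations, we find that $I_N$ converges in law to
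\[
\sum_if(z_i)\,e^{\gamma t_i}\int e^{-\gamma\mathcal D_i*\phi_\ell}\,W_i\,\d^2y,
\]
with independent marks $W_i$ of law $\mathsf Q_{z_i}$. Since $\int(1-e^{-me^{\gamma t}})e^{-\gamma_*t}\d t$ is proportional to $m^\alpha$, the Laplace transform of this sum at $u$, given $\mu$, is $\exp(-u^\alpha\mu(\Theta f^\alpha))$.
\end{proof}

\subsection{A compactness lemma}

Consider the averages $\int f(z)e^{-\mathcal X(\varphi)}\EP_N(\d z,\d\mathcal X)$, with $f$ continuous and $0\le\varphi\in\Co^\infty_c(\C)$. We call \emph{partition} a finite family $(\Xi_i)$ of smooth positive functions of finitely many such averages, with $\sum_i\Xi_i=1$. Each average has gradient $O(1/N)$ in each $x_j$, so $\Xi_i(\EP_N)$ is admissible for large $N$. These averages generate the Borel $\sigma$-field, so any finite measurable partition of the values of $\EP$ can be approximated by partitions in this sense.

\begin{lemma}\label{lem:cauchy}
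Let $V$ be bounded, continuous and strictly increasing on $[0,\infty)$. Let $\Theta^k(z)\ge0$ be measurable functions of $\EP_z$ such that the variables $\mu(\Theta^k\1_{\D_r})$ are tight. Suppose that the sequence
\[
k\mapsto\sum_i\E\big[\Xi_i(\EP)\,V(\mu(\Theta^kg_i))\big]
\]
is Cauchy, uniformly over all partitions and all $g_i\in\Co_c(\D_r;[0,1])$. Then there is a measurable function $\Theta(z)$ of $\EP_z$ such that $\mu(|\Theta^k-\Theta|\1_{\D_r})\to0$ in probability. The same holds if the $g_i$ range instead over the indicators of compact subsets of $\D_r$ with null boundary.
\end{lemma}

\begin{proof}
By approximation and dominated convergence, $\E V(\mu(\Theta^kg))$ is Cauchy uniformly over all measurable $g=g(\EP,z)\in[0,1]$ vanishing outside $\D_r$. Choose for $g$ the indicator of $\{\Theta^k>\Theta^{k'}\}\cap\D_r$. Then $V(\mu(\Theta^kg))-V(\mu(\Theta^{k'}g))$ is non-negative and its mean tends to $0$. By tightness, $\mu((\Theta^k-\Theta^{k'})_+\1_{\D_r})\to0$ in probability as $k,k'\to\infty$. Hence a subsequence converges almost surely in $L^1(\D_r,\mu)$ and $\mu$-almost everywhere. Let $\Theta$ be its lower limit.
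\end{proof}

\subsection{Proof of Theorem \ref{thm:all}(i)}

Let $\mu_{N,\eta}=Z_N^{-1}e^{\gamma\Psi^\eta}\d^2z$ and $W=e^{\gamma(\xi+Y)}$. By \eqref{sub} and Jensen's inequality, for $f\ge0$ supported in $\overline{\D_r}$,
\begin{equation}\label{eta}
e^{-\gamma\eta^2/2}\mu_N^\gamma(f)\le\mu_{N,\eta}(f)\le\mu_N^\gamma(f*\phi_\eta),
\end{equation}
where the convolution is in the variable $x$. The upper bound in \eqref{comp}, with $\eta=1$ and a fixed large $\ell$, and Lemma \ref{lem:transl} show that $\mu_N^\gamma(\D_r)$ is tight for every $r<1$.

\emph{Step 1: removing $R$.} The function $U$ is subadditive. So for $0\le f\le A\1_{\D_r}$,
\[
\big|U(M_N(We^{\pm\gamma R}f))-U(M_N(Wf))\big|\le\gamma\ell^{-1/32}+1\wedge A\,M_N\big(We^{\gamma R}\1_{R>\ell^{-1/32}}\1_{\D_r}\big).
\]
Combining this with \eqref{comp} and Lemmas \ref{lem:bad} and \ref{lem:transl}, we obtain
\begin{equation}\label{key}
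\limsup_{N\to\infty}\Big|\sum_i\E\big[\Xi_i(\EP_N)\big(U(\mu_{N,\eta}(f_i))-U(M_N(Wf_i))\big)\big]\Big|\le\epsilon(\ell).
\end{equation}
Here $\epsilon(\ell)\to0$ as $\ell\to\infty$ for fixed $\eta,r,A$. This bound is uniform over all partitions and all measurable $0\le f_i\le A\1_{\D_r}$, which may depend on $N$.

\emph{Step 2: the limit for fixed $\eta,\ell$.} The field $\xi$ is a local continuous function of the configuration and is bounded above. The field $Y$ is independent and has finite range. Therefore, jointly with $\EP_N$, the empirical field of $W$ converges in law, and the limit $\mathsf Q_z$ is the law of $W$ under $\EP_z\otimes\operatorname{Law}(Y)$. Also $\E W^2$ is bounded. By Skorokhod's theorem, we can apply Lemma \ref{lem:weight} conditionally on $(X,Y)$. It provides a function $\Theta^{\eta,\ell}(z)$ of $\EP_z$.

Let $\Theta^k=\Theta^{1/k,\ell_k}$, where $\ell_k\to\infty$ fast enough. By \eqref{eta} and \eqref{key}, there is a sequence $\epsilon_k\to0$ such that
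\begin{equation}\label{key2}
\limsup_{N\to\infty}\Big|\sum_i\E\big[\Xi_i(\EP_N)U(\mu_N^\gamma(f_i))\big]-\sum_i\E\big[\Xi_i(\EP)U_\alpha(\mu(\Theta^kf_i^\alpha))\big]\Big|\le\epsilon_k
\end{equation}
for all partitions and all $f_i\in\Co_c(\D_{1-1/k};[0,k])$.

\emph{Step 3: the limit $k\to\infty$.} Applying \eqref{key2} to small multiples of a fixed test function, we deduce from the tightness of $\mu_N^\gamma$ that the variables $\mu(\Theta^k\1_{\D_r})$ are tight. The first sum in \eqref{key2} does not depend on $k$, so Lemma \ref{lem:cauchy} applies with $V=U_\alpha$. By a diagonal argument in $r$, it yields a function $\Theta_\gamma$ on $\D$ such that
\begin{equation}\label{key3}
\sum_i\E\big[\Xi_i(\EP_N)U(\mu_N^\gamma(f_i))\big]\to\sum_i\E\big[\Xi_i(\EP)U_\alpha(\mu(\Theta_\gamma f_i^\alpha))\big]
\end{equation}
for all $0\le f_i\in\Co_c(\D)$. This is the claimed joint convergence.

\emph{Step 4: positivity.} Fix $\eta=1$ and a large $\ell$, and let $W^-=We^{-\gamma R}$. Then $\E|\log W^-|\le C$ on $\Lambda$, and $\theta^{-1}W^-\ge1-\1_{W^-<\theta}$ for $\theta>0$. We use the lower bound in \eqref{comp}, Lemma \ref{lem:transl} for the weight $\1_{W^-<\theta}$, Lemma \ref{lem:weight} for the weight $1$, and then \eqref{eta} and \eqref{key3}. This gives
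\[
\E U_\alpha\big(\theta^{-\alpha}\mu(\Theta_\gamma g)\big)\ge\E U_\alpha\big(c\,\mu(g)\big)-\omega\big(C/\log\theta^{-1}\big).
\]
By approximation, this holds for every measurable $g(\EP,z)\in[0,1]$ vanishing outside $\D_r$. Take for $g$ the indicator of $\{\Theta_\gamma=0\}\cap\D_r$ and let $\theta\to0$. We find that $\mu(\Theta_\gamma=0)=0$. Finally, we redefine $\Theta_\gamma=1$ on the $\mu$-null set where it equals $0$ or $\infty$. \qed

\section{The maximum: Proof of Theorem \ref{thm:all}(ii)}

In this section, $\mu=\mu_\G^{\gamma_*}$ and the constants do not depend on $\gamma$. For a compact set $A\subset\overline{\D_r}$ with null boundary, let $\mathcal X_N(A)=\max_A\Psi_N-m_N$, and let $A_N$ be the $N^{-1/2}$-neighborhood of $A$. For $\gamma>\max(1,2\gamma_*)$,
\begin{equation}\label{soft}
\mu_N^\gamma(A)\le e^{(\gamma-2\gamma_*)\mathcal X_N(A)}\mu_N^{2\gamma_*}(\overline{\D_r}),\qquad e^{\gamma\mathcal X_N(A)}\le C\gamma\,\mu_N^\gamma(A_N).
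\end{equation}
The first bound is immediate. The second one uses subharmonicity, as in \cite[Section 3]{Lam20}: apply \eqref{sub} at scale $\eta=\gamma^{-1/2}$, then Jensen's inequality and $\phi_\eta\le C\gamma$. By \eqref{soft} and Theorem \ref{thm:all}(i), the variables $\mathcal X_N(\overline{\D_r})$ are tight.

Fix $y\in\R$ and let $y_\pm=y\pm\gamma^{-1/2}$. By \eqref{soft},
\[
U\big(e^{-\gamma y_+}\mu_N^\gamma(A)\big)-U\big(e^{-\sqrt\gamma-2\gamma_*y}\mu_N^{2\gamma_*}(\overline{\D_r})\big)\le\1_{\mathcal X_N(A)>y}\le U\big(e^{-\gamma y_-}\mu_N^\gamma(A_N)\big)+C\gamma e^{-\sqrt\gamma}.
\]
As $\alpha\to0$, $U_\alpha$ converges uniformly to $U_0(t)=1-e^{-t}$. Hence Theorem \ref{thm:all}(i) gives
\begin{equation}\label{maxkey}
\limsup_{N\to\infty}\Big|\sum_i\E\big[\Xi_i(\EP_N)\1_{\mathcal X_N(A_i)>y}\big]-\sum_i\E\big[\Xi_i(\EP)U_0\big(e^{-\gamma_*y}\mu(\Theta_\gamma\1_{A_i})\big)\big]\Big|\le\epsilon(\gamma,y),
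\end{equation}
where $\epsilon(\gamma,y)\to0$ as $\gamma\to\infty$, uniformly over the partitions and the sets $A_i$.

Take first the trivial partition and $A=\overline{\D_r}$. The tightness of $\mathcal X_N(\overline{\D_r})$ and \eqref{maxkey} show that $\log\mu(\Theta_\gamma\1_{\D_r})$ is tight as $\gamma\to\infty$. Then \eqref{maxkey} with $y=0$ allows us to apply Lemma \ref{lem:cauchy} with $V=U_0$, along integer values of $\gamma$. We obtain a function $\Theta_\infty$ such that $\mu(|\Theta_\gamma-\Theta_\infty|\1_{\D_r})\to0$ in probability for every $r<1$, and $0<\mu(\Theta_\infty\1_{\D_r})<\infty$. It remains to let $\gamma\to\infty$ in \eqref{maxkey}. \qed

\section{The range $\beta\le2$: Proof of Theorem \ref{thm:main}}\label{sect:high}

\begin{lemma}\label{lem:conc}
Let $0<\beta\le2$. If $f$ is a bounded continuous function of the configuration which changes by at most $A/N$ when one particle is moved, then
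\[
\P_N[|f-\E f|>u]\le2e^{-cNu^2/A^2}.
\]
Moreover, $\EP_N$ converges in probability to a deterministic limit, with $\EP_z$ independent of $z$.
\end{lemma}

\begin{proof}
Restrict the particles in \eqref{gas} to a finite grid. For $\beta=2$, we get a determinantal measure on $N$-element subsets, whose generating polynomial is strongly log--concave. By \cite{ALOV24}, this property is preserved when all the weights are raised to the power $\beta/2\le1$. The concentration bound holds for every $N$-homogeneous strongly log--concave measure, with an absolute constant $c$, by \cite{CGM21}. It passes to the limit as the grid fills the plane.

By \cite[Theorem 1]{LS17}, $\EP_N$ satisfies a large deviation principle at speed $N$, with a good rate function of the form $\int I(\EP_z)\sigma(\d z)$. Suppose that there are two minimizers. They are separated by one of the averages used to define partitions. This average then takes values near each of two distinct numbers with probability $e^{-o(N)}$, which contradicts the concentration bound. So the minimizer is unique and $\EP_N$ converges to it. The rate function is invariant under measure--preserving rearrangements of $z$, so the minimizer does not depend on $z$.
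\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:conc}, Theorem \ref{thm:all} applies to the whole sequence and $\Theta_\infty$ is a constant. This proves (i).

For (ii), let $e_N(z)=Z_N^{-1}\E e^{\gamma\Psi_N(z)}$. By Theorem \ref{thm:FH}, $c\le e_N\le C$ on $\D_r$. In the subcritical phase, $c_\ell=Z_N^{-1}\E e^{\gamma\G^\ell}\le C$. Applying \eqref{comp} to $F(h)=e^{\gamma h(x)}$, together with Lemma \ref{lem:bad} and \eqref{L1}, we get
\begin{equation}\label{mean}
\lim_{\eta\to0}\ \limsup_{\ell\to\infty}\ \limsup_{N\to\infty}\ \sup_{\D_r}\Big|\frac{c_\ell\,\E W}{e_N}-1\Big|=0 .
\end{equation}
Fix $0\le f\in\Co_c(\D_r)$. By \eqref{L1} and \eqref{key}, the quantities $\E U(\mu_N^\gamma(f/e_N))$ and $\E U(M_N(fW/e_N))$ have the same behavior in this iterated limit.

For fixed $\eta,\ell$ and bounded $g$, the variance of $\int_{\D_r}g\,W/e_N\,\d^2z$ is $O(1/N)$, by Lemma \ref{lem:conc} and the finite range of $Y$. So, along any subsequence for which $\E W/e_N$ has a weak limit $\overline W$ in $L^2(\D_r)$, the weights $W/e_N$ converge weakly to $\overline W$ in probability. By \eqref{mean}, $c_\ell\overline W$ is uniformly close to $1$. Lemma \ref{lem:weight} now gives $\E U(\mu_N^\gamma(f/e_N))\to\E U(\mu_\G^\gamma(f))$, which is (ii).
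\end{proof}

\section{Gaussian approximation: Proof of Proposition \ref{prop:comp}}\label{sect:gauss}

From now on, $\beta>0$ is again arbitrary.

\subsection{Notation}

Let $\delta=(1-r)/20$. We denote by $\|\cdot\|_{\psi_1}$ and $\|\cdot\|_{\psi_2}$ the sub--exponential and sub--Gaussian Orlicz norms. For a kernel $K$, let
\[
\langle K\rangle=\iint_{x\ne y}K(x,y)\,\nu(\d x)\nu(\d y).
\]
Let $\B(a)$ be the smallest number $\B\ge1$ such that
\begin{equation}\label{B}
|\nu(\varphi)|\le\B\,s^{3/4}
\end{equation}
for all $s\in\{1,2,4,\dots\}$ and all $\varphi$ supported in $D(a,s)$ with $\|\nabla^j\varphi\|_\infty\le s^{-j}$, $0\le j\le8$. For fixed $N$, this is a bounded Lipschitz function of $a$ and of the configuration. We have $|\nu|(D(a,s))\le C\B(a)s^2$ for $s\ge1$.

\begin{lemma}\label{lem:B}
We have $\|\B(a)\|_{\psi_2}\le C$ for $|a|\le\frac{1+r}2\sqrt N$.
\end{lemma}

\begin{proof}
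Let $\varphi$ be as in \eqref{B}, but with only four derivatives controlled. If $s\le\delta\sqrt N$, Theorem \ref{thm:known}(a) gives $\P_N[|\nu(\varphi)|\ge u]\le\min(Ce^{-cu},e^{Cs^2-cu^2})$, so that $\|\nu(\varphi)\|_{\psi_2}\le C\sqrt s$.

If $s>\delta\sqrt N$, then $\varphi$ is bounded in $\Co^4(\C)$ as a function of $z$. For every bounded function $f$ of $z$,
\begin{equation}\label{macro}
\sup_N\|\nu(f)\|_{\psi_1}\le C\|f\|_{\Co^4(\C)} .
\end{equation}
Indeed, by Theorem \ref{thm:known}(c) we may cut $f$ off outside a large fixed disk, and we then use Theorem \ref{thm:known}(b) and the uniform boundedness principle. Together with the first bound of Theorem \ref{thm:known}(c), this gives $\|\nu(\varphi)\|_{\psi_2}\le C(N\log N)^{1/4}$.

In both cases, $\|\nu(\varphi)\|_{\psi_2}\le Cs^{2/3}$. Now write each test function in \eqref{B} as a Fourier series multiplied by a fixed cutoff at scale $s$. The coefficient of the mode $k\in\Z^2$ is $O((1+|k|)^{-8})$, while four derivatives of this mode cost $O((1+|k|)^4)$. So the supremum of $|\nu(\varphi)|$ at scale $s$ has $\psi_2$-norm at most $Cs^{2/3}$. Finally, $s^{2/3-3/4}$ is summable over dyadic $s$.
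\end{proof}

\subsection{Ward's identity}

Identify vector fields with functions $v:\C\to\C$. For $v$ smooth with compact support, let
\[
\partial_v=\sum_jv(x_j)\cdot\nabla_j,\qquad k_v(x,y)=\frac{v(x)-v(y)}{x-y}.
\]
The density of $(x_1,\dots,x_N)$ is proportional to $e^{-\mathcal H}$, where $\mathcal H=-\frac\beta2\sum_{i\ne j}\log|x_i-x_j|+\frac\beta2\sum_j|x_j|^2$. With $\Sc[v]=\partial_v\mathcal H-X(\dv v)$, an integration by parts gives
\begin{equation}\label{ward}
\E\big[\Sc[v]\,\Phi\big]=\E\big[\partial_v\Phi\big]
\end{equation}
for any locally Lipschitz $\Phi$ which, with its gradient, has polynomial growth.

Substitute $X=\rho+\nu$ and use that $\int\rho(\d y)/(x-y)=\bar x$ on the support of $\rho$. We obtain
\begin{equation}\label{score}
\Sc[v]=\nu(\mathcal Lv)-\frac\beta2\langle\Re k_v\rangle-X(\dv v),\qquad\mathcal Lv(x):=\beta\Re\Big(\bar x\,v(x)-\int k_v(x,y)\rho(\d y)\Big).
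\end{equation}
On the support of $\rho$, we have $\mathcal Lv(x)=\beta\Re\int v(y)\rho(\d y)/(x-y)$. By the Cauchy--Pompeiu formula, if $f$ is real, smooth and compactly supported in $D(0,\sqrt N)$, then
\begin{equation}\label{inv}
\mathcal L(\beta^{-1}\dbar f)=f\quad\text{on }\C .
\end{equation}

For $a\in\Lambda$ and $1\le\ell\le\delta\sqrt N$, define
\[
u_a(x)=L_\ell(x-a)+\log|1-\bar ax/N|,\qquad v_a=v_a^\ell=\beta^{-1}\chi_0(\cdot/\sqrt N)\,\dbar u_a,
\]
where $\chi_0\in\Co_c^\infty(\D_{1/r})$ equals $1$ near $\overline\D$. We abbreviate $\Sc(a)=\Sc[v_a]$ and $\partial_a=\partial_{v_a}$. For all $j\ge0$,
\begin{equation}\label{vest}
|\nabla^jv_a(x)|\le C_j(\ell+|x-a|)^{-1-j}.
\end{equation}

Let $\varsigma$ be the uniform probability measure on the circle $|y|=\sqrt N$. On this circle, $u_a=\log\sqrt N+2\Re\log(1-\bar ay/N)$, and the Cauchy integral of this function is $\log\sqrt N+\log(1-\bar ax/N)$. Also, the normal derivative of $u_a$ equals $N^{-1/2}$ there. Hence
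\begin{equation}\label{va}
\mathcal Lv_a=L_\ell(\cdot-a)-\log\sqrt N\ \text{ on }D(0,\sqrt N),\qquad\dv(v_a\rho)=\beta^{-1}\big(\phi_\ell(\cdot-a)-\varsigma\big).
\end{equation}
In particular, for $b\in\Lambda$ and $0<s\le\ell$,
\begin{equation}\label{cov}
\rho\big(v_a\cdot\nabla L_s(\cdot-b)\big)=C_1*\phi_s(a-b).
\end{equation}

\subsection{Technical estimates}

The next lemma is deterministic. It shows that $\partial_a$ acts almost like a Cameron--Martin shift.

\begin{lemma}\label{lem:der}
Fix $\eta\in(0,1]$. For $1\le\ell\le\delta\sqrt N$ and $a,b\in\Lambda$, with $\B=\B(a)+\B(b)$,
\begin{gather}
|\partial_a\B(b)|\le C\B,\label{der1}\\
|\partial_a\Psi^\eta(b)-C_1(a-b)|+|\partial_a\Psi^\ell(b)-C_2(a-b)|\le C\ell^{-1}\B,\label{der2}\\
|\partial_a\Sc(b)-C_2(a-b)|\le C\ell^{-1/8}\B^2.\label{der3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{vest} and a dyadic summation, for $s\ge1$,
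\begin{equation}\label{vmass}
X(|v_a|\1_{D(b,s)})\le X(|v_a|\1_{D(a,s)})+Cs^{-1}X(D(b,s))\le C\B s .
\end{equation}
So $|\partial_a\nu(\varphi)|\le C\B$ for every test function in the definition of $\B(b)$. This proves \eqref{der1}.

For $t\ge1$, let $d_t(x)=t+\min(|x-a|,|x-b|)$. Take a Whitney partition of unity $(\chi_i)$ for $d_t$. Thus $\chi_i$ is supported in $D(c_i,s_i/100)$ with $s_i=d_t(c_i)$, it satisfies $|\nabla^j\chi_i|\le C_js_i^{-j}$, and a bounded number of the $s_i$ lie in each dyadic interval. With $t=1$, we deduce from \eqref{B} that
\begin{equation}\label{lin}
|\nabla^jh|\le d_1^{-1-j}\ \text{ for }0\le j\le8\qquad\Longrightarrow\qquad|\nu(h)|\le C\B\sum_is_i^{-1/4}\le C\B .
\end{equation}
We have $\partial_a\Psi^s(b)=X(v_a\cdot\nabla L_s(\cdot-b))$. For $s\in\{\eta,\ell\}$, this test function satisfies the hypothesis of \eqref{lin} after multiplication by $c\ell$. Since $|C_1*\phi_\eta-C_1|\le C/\ell$, the bound \eqref{der2} follows from \eqref{cov}.

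We turn to \eqref{der3}. Let
\[
K=\big(v_a(x)\cdot\nabla_x+v_a(y)\cdot\nabla_y\big)k_{v_b}=k_{v_a\cdot\nabla v_b}-k_{v_a}k_{v_b}.
\]
Differentiating \eqref{score}, with $\partial_a\nu=-\dv(v_a\nu)-\dv(v_a\rho)$ and \eqref{va}, we find
\begin{equation}\label{dS}
\partial_a\Sc(b)=X(v_a\cdot\nabla\mathcal Lv_b)-\frac\beta2\langle\Re K\rangle+\nu(h_1)-\nu(h_2)-X(v_a\cdot\nabla\dv v_b),
\end{equation}
where
\[
h_1=\Re\int k_{v_b}(\cdot,y)\,\phi_\ell(y-a)\,\d^2y,\qquad h_2=\Re\int k_{v_b}(\cdot,y)\,\varsigma(\d y).
\]
The last term in \eqref{dS} is bounded by $CX(d_\ell^{-4})\le C\B\ell^{-2}$. Splitting $k_{v_b}$ into its two terms expresses $h_1$ through the Cauchy transforms of $\phi_\ell(\cdot-a)$ and $v_b\phi_\ell(\cdot-a)$. So \eqref{lin} applies to $c\ell h_1$, and $|\nu(h_1)|\le C\B/\ell$.

\emph{The boundary terms.} Let $\theta=N^{-1/16}$. Let $\chi$ be a smooth cutoff supported in $D(0,(1-\theta)\sqrt N)$ and equal to $1$ on $D(0,(1-2\theta)\sqrt N)$. By \eqref{B}, $|\nu(\chi)|\le C\B\theta^{-8}N^{3/8}=C\B N^{7/8}$. Since $\nu(1)=0$, this gives
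\begin{equation}\label{edge}
|\nu|(1-\chi)\le C\B N^{15/16}.
\end{equation}
We have $|h_2|\le C/N$ on $\C$, and $h_2$ is harmonic inside the circle, where $\int\varsigma(\d y)/(x-y)=0$. Hence \eqref{B} gives $|\nu(\chi h_2)|\le C\B N^{-1/8}$, and then $|\nu(h_2)|\le C\B N^{-1/16}$ by \eqref{edge}.

By \eqref{va}, the functions $v_a\cdot\nabla\mathcal Lv_b$ and $v_a\cdot\nabla L_\ell(\cdot-b)$ agree inside the circle. Outside it, both are $O(1/N)$ by \eqref{vest}. So by \eqref{edge}, the first term of \eqref{dS} equals $\partial_a\Psi^\ell(b)+O(\B N^{-1/16})$. Note that $N^{-1/16}\le\ell^{-1/8}$.

\emph{The quadratic term.} Use the partition for $t=\ell$, and let $K_{ij}=\chi_i(x)\chi_j(y)K(x,y)$. By symmetry, assume that $s=s_i\le s'=s_j$.

If $|c_i-c_j|\ge s'/10$, then $|K_{ij}|\le Cs^{-3}s'^{-1}$ by \eqref{vest}. Each derivative in $x$ costs a factor $C/s$, and each derivative in $y$ costs $C/s'$. Applying \eqref{B} in both variables,
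\[
|\langle K_{ij}\rangle|\le C\B^2s^{-9/4}s'^{-1/4}.
\]

Otherwise $s'\le2s$, and $|\nabla^pK_{ij}|\le Cs^{-4}|x-y|^{-p}$ for $p\le8$. Fix $x$ and split the integral in $y$ with a smooth cutoff around $x$ at scale $s^{7/8}$. By \eqref{B} at scale $s$, the outer part is at most $Cs^{-4}\B\,(s^{1/8})^8s^{3/4}=C\B s^{-9/4}$. Applying \eqref{B} to the cutoff itself gives $|\nu|(D(x,s^{7/8}))\le C\B s^{7/4}$, so the inner part obeys the same bound. Integrating in $x$ against $|\nu|$, we get $|\langle K_{ij}\rangle|\le C\B^2s^{-1/4}$.

Summing over $i,j$ gives $|\langle K\rangle|\le C\B^2\ell^{-1/4}$. Together with \eqref{der2}, this proves \eqref{der3}.
\end{proof}

We also need to know that $\Sc(a)$ is close to $\Psi^\ell(a)$. This rests on the following bound, which is proved in Section \ref{sect:ani}.

\begin{proposition}\label{prop:ani}
Let $a\in\Lambda$ and $1\le s\le\delta\sqrt N$. If $v$ is supported in $D(a,s)$ and $\|\nabla^jv\|_\infty\le s^{-1-j}$ for $0\le j\le20$, then $\|\langle\Re k_v\rangle\|_{\psi_1}\le Cs^{-1/16}$.
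\end{proposition}

\begin{lemma}\label{lem:A}
Let $\mathcal A^\ell(a)=\Psi^\ell(a)-\mathfrak m-\Sc[v_a^\ell]$. For $N\ge N_0(\ell)$, we have $\sup_{a\in\Lambda}\|\mathcal A^\ell(a)\|_{\psi_1}\le C\ell^{-1/16}$.
\end{lemma}

\begin{proof}
If $1\le s\le s'\le\min(2s,\delta\sqrt N)$, then $v=v_a^s-v_a^{s'}$ is supported in $D(a,s')$. By \eqref{score} and \eqref{inv},
\[
\mathcal A^s(a)-\mathcal A^{s'}(a)=\frac\beta2\langle\Re k_v\rangle+\nu(\dv v).
\]
By Proposition \ref{prop:ani} and Lemma \ref{lem:B}, this has $\psi_1$-norm at most $Cs^{-1/16}$. Summing over dyadic scales, it remains to show that $\sup_a\|\mathcal A^{\delta\sqrt N}(a)\|_{\psi_1}\to0$.

So let $\ell=\delta\sqrt N$. By compactness, we may assume that $a/\sqrt N$ converges. The number $\Sigma^2=C_2(0)$ does not depend on $N$. By Theorem \ref{thm:known}(b) and \eqref{macro}, the Laplace transform of $Q=\Psi^\ell(a)-\mathfrak m$ converges to $e^{t^2\Sigma^2/2}$. In particular $\E Q^2\to\Sigma^2$. By \eqref{ward} and Lemma \ref{lem:der},
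\[
\E[\Sc(a)Q]=\E[\partial_aQ]\to\Sigma^2,\qquad\E[\Sc(a)^2]=\E[\partial_a\Sc(a)]\to\Sigma^2 .
\]
Therefore $\mathcal A^\ell(a)=Q-\Sc(a)\to0$ in $L^2$.

At this scale, \eqref{dS} and $|\nu|(\C)=2N$ give the deterministic bound $|\partial_a\Sc(a)|\le C$. By \eqref{ward}, $\frac{\d}{\d t}\E e^{t\Sc(a)}=t\,\E[e^{t\Sc(a)}\partial_a\Sc(a)]$, so that $\E e^{t\Sc(a)}\le e^{Ct^2}$. Thus every exponential moment of $\mathcal A^\ell(a)$ stays bounded, and the convergence to $0$ holds in $\psi_1$.
\end{proof}

\subsection{The interpolation}

For $t\in[0,1]$, the Gaussian field $G_t=\sqrt{2t-t^2}\,\G^\ell+\sqrt t\,Y$ has covariance $2tC_1-t^2C_2$. Let $\theta(t)=e^{\kappa t}-1$, where $\kappa$ is a large constant, and define
\[
h_t^\pm=\Psi^\eta-t\,\Sc+G_t\pm\theta(t)\,\ell^{-1/8}\B^2\quad\text{on }\Lambda .
\]
Let $\Phi^\pm(t)=\E[\Xi F(h_t^\pm)]$. For fixed $N$, the fields $\Sc$ and $\B$ are bounded and $\Psi^\eta$ grows logarithmically in the $x_j$, which justifies the following computation.

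We differentiate in $t\in(0,1)$. We treat the term coming from $G_t$ by Gaussian integration by parts, and the term coming from $\Sc(a)$ by \eqref{ward}. With $F',F''$ evaluated at $h_t^\pm$, this gives
\begin{align*}
\frac{\d\Phi^\pm}{\d t}={}&\E\,\Xi\iint\Big[(C_1-tC_2)(a-b)-\partial_ah_t^\pm(b)\Big]F''(\d a,\d b)\\
&+\E\,\Xi\int\Big[\pm\theta'(t)\,\ell^{-1/8}\B(a)^2-\partial_a\log\Xi\Big]F'(a)\,\tau(\d a).
\end{align*}
By Lemma \ref{lem:der}, the first bracket is bounded in absolute value by
\[
C(1+\theta(t))\,\ell^{-1/8}\big(\B(a)^2+\B(b)^2\big).
\]
Here \eqref{der1} controls the derivative of the drift. Since $\Xi$ is admissible, \eqref{vest} and \eqref{vmass} give $|\partial_a\log\Xi|\le C\ell^{-1}+C\B(a)N^{-1/4}$. By \eqref{F2} and the symmetry of $F''$, we conclude that
\[
\pm\frac{\d\Phi^\pm}{\d t}\ge\ell^{-1/8}\big(\theta'(t)-C(1+\theta(t))\big)\,\E\,\Xi\int\B(a)^2F'(a)\,\tau(\d a).
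\]
This is non-negative once $\kappa\ge C$, and $C$ does not depend on $\ell,N,F$ or $\Xi$. Hence $\Phi^-(1)\le\E[\Xi F(\Psi^\eta)]\le\Phi^+(1)$.

Finally, $\Psi^\eta-\Sc=\xi+\mathcal A^\ell$ and $F$ is increasing. So \eqref{comp} holds with
\[
R=|\mathcal A^\ell|+\theta(1)\,\ell^{-1/8}\B^2,
\]
and \eqref{Rest} follows from Lemmas \ref{lem:B} and \ref{lem:A}. \qed

\section{The anisotropy: Proof of Proposition \ref{prop:ani}}\label{sect:ani}

A rearrangement of the bulk which preserves area is unlikely to lower the energy by much. We construct a random rearrangement whose average effect on the energy is proportional to $\langle\Re k_v\rangle$, up to a small error.

\subsection{Preliminary lemma}

Fix $a$, $s$ and $v$ as in Proposition \ref{prop:ani}. Write $d=|x-y|$. For a kernel $K$, the notation $K=\mathcal O(g(d))$ means that $K(x,y)=0$ unless $x\in D(a,4s)$, and that
\[
|\nabla_x^i\nabla_y^jK|\le C\,g(d)\,(d\wedge s)^{-i}\,d^{-j},\qquad0\le i,j\le8 .
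\]
Let $g_0(d)=s^{-2}(1+d)^{1/4}$ for $d\le s$, and $g_0(d)=s^{-3/4}/d$ for $d>s$.

\begin{lemma}\label{lem:kernel}
If $K=\mathcal O(g_0(d))$, then $\|\langle K\rangle\|_{\psi_1}\le C$.
\end{lemma}

\begin{proof}
Decompose $K$ smoothly into the part $d\le2$ and dyadic parts $d\asymp u$, $u\ge1$. By Lemma \ref{lem:B}, all the products $\B(b)\B(b')$ with $b,b'\in D(a,8s)$ are bounded in $\psi_1$.

For $d\le2$, we cover $D(a,4s)$ by $O(s^2)$ unit disks and bound $\nu$ by $|\nu|$. This part contributes $O(1)$. For $1\le u\le s$, we use a partition of unity in $x$ with $O(s^2/u^2)$ pieces at scale $u$, and we apply \eqref{B} in both variables. This part contributes
\[
C\,(s/u)^2\cdot s^{-2}u^{1/4}\cdot u^{3/2}=Cu^{-1/4}.
\]
For $u>s$, the contribution is at most $Cs^{-3/4}u^{-1}(su)^{3/4}=Cu^{-1/4}$. These bounds are summable.
\end{proof}

\subsection{Moving the particles in a random ellipse}

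Let $t=s^{-1/16}$, and let $A$ be the time--$t$ map of the linear flow $\dot q=\mathbf i(2q+\bar q)$. It preserves area and the ellipse $\mathcal E=\{3(\Re q)^2+(\operatorname{Im}q)^2\le1\}$. Let $T=A$ on $\mathcal E$ and $T=\mathrm{Id}$ elsewhere. Define
\[
J(p,p')=\1_{p\in\mathcal E}\,(1+\1_{p'\notin\mathcal E})\,\log\frac{|Tp-Tp'|}{|p-p'|}.
\]
The symmetrization of $J$ is $\log(|Tp-Tp'|/|p-p'|)$. We claim that
\begin{gather}
\int_{\mathcal E}\big|J(p,p+q)-t\Re(\mathbf i\,\bar q/q)\big|\,\d^2p\le C\big(t^2+|q|^{1/4}\big)\quad\text{for all }q\ne0,\label{J1}\\
\int_{\mathcal E}|J(p,p+q)|\,\d^2p\le C/|q|\quad\text{for }|q|\ge1/2.\label{J2}
\end{gather}
Indeed, if $p+q\in\mathcal E$, then $J=\log|Aq/q|=t\Re(\mathbf i\bar q/q)+O(t^2)$. The remaining points $p$ have area $O(|q|\wedge1)$, and for them $|Ap-(p+q)|\ge\operatorname{dist}(p+q,\mathcal E)$. So they contribute $O(|q|\log(8/|q|))$ when $|q|\le4$. For $|q|>4$, we have $|J|\le C/|q|$.

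For $b\in D(a,2s)$ and $\zeta\in\C$ with $\sqrt s\le|\zeta|\le2\sqrt s$, consider the map $x\mapsto b+\zeta\,T((x-b)/\zeta)$. It is an area--preserving bijection, equal to the identity outside $D(a,4s)$, and so it preserves $\rho$. The energy $\mathcal H$ equals $-\frac\beta2\langle\log|x-y|\rangle$ plus terms which depend only on the particles outside $D(0,\sqrt N)$. A change of variables therefore gives
\[
\E\exp\Big(\frac\beta2\Big\langle J\Big(\frac{x-b}\zeta,\frac{y-b}\zeta\Big)\Big\rangle\Big)=1 .
\]

We average over $(b,\zeta)$ with the probability density
\[
\varpi(b,\zeta)=\varpi_1(\zeta)\Big(\varpi_0(b)+c_0\Re\big(-\mathbf i\,\dbar v(b)\,\bar\zeta/\zeta\big)\Big).
\]
Here $\varpi_0$ is a smooth probability density at scale $s$, supported in $D(a,2s)$ and at least $cs^{-2}$ on $D(a,s)$. The function $\varpi_1$ is a smooth radial probability density at scale $\sqrt s$, supported in the annulus above. The constant $c_0>0$ is small enough that $\varpi\ge0$. Let $\bar J$ be the averaged kernel. By Jensen's inequality,
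\begin{equation}\label{jensen}
\E\exp\big(\tfrac\beta2\langle\bar J\rangle\big)\le1 .
\end{equation}

In the variables $p=(x-b)/\zeta$ and $q=(y-x)/\zeta$,
\begin{equation}\label{Jbar}
\bar J(x,y)=\iint\varpi(x-\zeta p,\zeta)\,|\zeta|^4\,J(p,p+q)\,\frac{\d^2p\,\d^2q}{|q|^2},\qquad\zeta=\frac{y-x}q .
\end{equation}
The integration is over $p\in\mathcal E$ and $|q|\asymp d/\sqrt s$. All the dependence on $(x,y)$ is now in the smooth factor $\varpi\,|\zeta|^4$, which is $\mathcal O(1/s)$ for each fixed $(p,q)$.

For $d\le s$, we use \eqref{J1} to replace $J$ by $t\Re(\mathbf i\bar q/q)$. We then replace $\varpi(x-\zeta p,\zeta)$ by $\varpi(x,\zeta)$, with an error $\mathcal O(ts^{-3/2})$. Since $\bar q/q=(\zeta/\bar\zeta)\,\overline{(x-y)}/(x-y)$, integrating over the argument of $\zeta$ gives
\begin{equation}\label{near}
\bar J(x,y)=\kappa_s\Re\Big(\dbar v(x)\frac{\overline{x-y}}{x-y}\Big)+\mathcal O\Big(\frac{t^2+s^{-1/8}d^{1/4}}s\Big),\qquad\kappa_s=\frac{c_0\,t\,|\mathcal E|}2\int|\zeta|^2\varpi_1\asymp ts .
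\end{equation}
As $s^{-1/8}=t^2$, the error in \eqref{near} is $\mathcal O(\kappa_s\,t\,g_0(d))$. For $d>s$, \eqref{J2} and \eqref{Jbar} give $\bar J=\mathcal O(s^{-1/2}/d)$, which is also $\mathcal O(\kappa_s\,t\,g_0(d))$.

\subsection{Conclusion}

Let $\chi$ be a smooth cutoff at scale $s$, equal to $1$ on $D(a,2s)$ and supported in $D(a,3s)$. The kernel $\chi(x)(2-\chi(y))k_v(x,y)$ has symmetrization $k_v$. For $d\le s$ it coincides with $k_v$, and Taylor's formula gives
\[
k_v(x,y)=\partial v(x)+\dbar v(x)\frac{\overline{x-y}}{x-y}+\mathcal O(s^{-3}d).
\]
For $d>s$, it is $\mathcal O(1/(sd))$. Together with the two estimates on $\bar J$, this shows that
\[
K(x,y):=\chi(x)(2-\chi(y))\Re k_v(x,y)-\Re\partial v(x)\,\chi(y)-\kappa_s^{-1}\bar J(x,y)=\mathcal O(t\,g_0(d)).
\]
Since $\rho(\Re\partial v)=0$, we have
\[
\langle\Re k_v\rangle=\langle K\rangle+\nu(\Re\partial v)\big(\nu(\chi)-1\big)+\kappa_s^{-1}\langle\bar J\rangle .
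\]
By Lemma \ref{lem:kernel}, the first term has $\psi_1$-norm at most $Ct$. The second term is bounded by $C\B(a)^2s^{-1/2}$. By \eqref{jensen}, the positive part of the third term has $\psi_1$-norm at most $C/(ts)\le Ct$. Hence $\|\langle\Re k_v\rangle_+\|_{\psi_1}\le Cs^{-1/16}$. The same bound for $-v$ completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{AHM15} Y. Ameur, H. Hedenmalm, N. Makarov. Random normal matrices and Ward identities. \emph{Ann. Probab.} 43 (2015).
\bibitem{ALOV24} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. \emph{Ann. of Math.} 199 (2024).
\bibitem{AS21} S. Armstrong, S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.} 49 (2021).
\bibitem{BBNY19} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.} 23 (2019).
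\bibitem{Ber17} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22 (2017).
\bibitem{BGL24} M. Biskup, S. Gufler, O. Louidor. Near-maxima of the two-dimensional discrete Gaussian free field. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60 (2024).
\bibitem{BL18} M. Biskup, O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018).
\bibitem{BL20} M. Biskup, O. Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375 (2020).
\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung, A. Keles. Fisher--Hartwig asymptotics for non-Hermitian random matrices. arXiv:2512.09123.
\bibitem{BoL26} J. Boursier, T. Lebl\'e. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.
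\bibitem{CFG26} Y. Cai, X. Fang, F. Guo. Critical characteristic-polynomial chaos for complex iid matrices. arXiv:2611.01794.
\bibitem{CHM18} D. Chafa\"i, A. Hardy, M. Ma\"ida. Concentration for Coulomb gases and Coulomb transport inequalities. \emph{J. Funct. Anal.} 275 (2018).
\bibitem{CMN18} R. Chhaibi, T. Madaule, J. Najnudel. On the maximum of the C$\beta$E field. \emph{Duke Math. J.} 167 (2018).
\bibitem{CL25} G. Cipolloni, B. Landon. Maximum of the characteristic polynomial of i.i.d. matrices. \emph{Comm. Pure Appl. Math.} 78 (2025).
\bibitem{CL26} G. Cipolloni, B. Landon. Gaussian multiplicative chaos for i.i.d. matrices. arXiv:2605.29962.
\bibitem{CGM21} M. Cryan, H. Guo, G. Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions. \emph{Ann. Probab.} 49 (2021).
\bibitem{DZ14} J. Ding, O. Zeitouni. Extreme values for two-dimensional discrete Gaussian free field. \emph{Ann. Probab.} 42 (2014).
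\bibitem{DRSV14} B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330 (2014).
\bibitem{FHK12} Y. V. Fyodorov, G. A. Hiary, J. P. Keating. Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. \emph{Phys. Rev. Lett.} 108 (2012).
\bibitem{Joh98} K. Johansson. On fluctuations of eigenvalues of random Hermitian matrices. \emph{Duke Math. J.} 91 (1998).
\bibitem{JSW19} J. Junnila, E. Saksman, C. Webb. Decompositions of log-correlated fields with applications. \emph{Ann. Appl. Probab.} 29 (2019).
\bibitem{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
\bibitem{Lam20} G. Lambert. Maximum of the characteristic polynomial of the Ginibre ensemble. \emph{Comm. Math. Phys.} 378 (2020).
\bibitem{LLZ24} G. Lambert, T. Lebl\'e, O. Zeitouni. Law of large numbers for the maximum of the two-dimensional Coulomb gas potential. \emph{Electron. J. Probab.} 29 (2024).
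\bibitem{LLW19} G. Lambert, M. Ledoux, C. Webb. Quantitative normal approximation of linear statistics of $\beta$-ensembles. \emph{Ann. Probab.} 47 (2019).
\bibitem{LS17} T. Lebl\'e, S. Serfaty. Large deviation principle for empirical fields of log and Riesz gases. \emph{Invent. Math.} 210 (2017).
\bibitem{LS18} T. Lebl\'e, S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28 (2018).
\bibitem{NPV14} I. Nourdin, G. Peccati, F. Viens. Comparison inequalities on Wiener space. \emph{Stochastic Process. Appl.} 124 (2014).
\bibitem{PZ25} E. Paquette, O. Zeitouni. The extremal landscape for the C$\beta$E ensemble. \emph{Forum Math. Sigma} 13 (2025).
\bibitem{Pei25} L. Peilen. On the maximum of the potential of a general two-dimensional Coulomb gas. \emph{Electron. Commun. Probab.} 30 (2025).
\bibitem{Pow21} E. Powell. Critical Gaussian multiplicative chaos: a review. \emph{Markov Process. Related Fields} 27 (2021).
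\bibitem{RV07} B. Rider, B. Vir\'ag. The noise in the circular law and the Gaussian free field. \emph{Int. Math. Res. Not.} (2007).
\bibitem{Ser23} S. Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59 (2023).
\bibitem{WW19} C. Webb, M. D. Wong. On the moments of the characteristic polynomial of a Ginibre random matrix. \emph{Proc. Lond. Math. Soc.} 118 (2019).
\end{thebibliography}

\end{document}
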